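\documentclass[11pt,a4paper]{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\begin{document}

\title{Chords of longest cycles in graphs of large minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{125mm}
{\bf Abstract.}
We prove that every longest cycle in a 2-connected graph of minimum degree at least $300\,000$ has a chord. This settles Thomassen's chord conjecture for graphs of large minimum degree, and in particular for highly connected graphs. We also construct 2-connected graphs with a longest cycle all of whose vertices have a neighbour outside the cycle, which disproves a conjecture of Zhan. The chord conjecture remains open for small minimum degree.
\end{minipage}
\end{center}

\vspace{8mm}

\section{Introduction}

Thomassen conjectured in 1976 that every longest cycle in a 3-connected graph has a chord. This was verified by Zhang~\cite{Zh87} for planar graphs which are cubic or have minimum degree at least 4, by Birmel\'e~\cite{Bi08} for graphs with no $K_{3,3}$-minor, and by Thomassen for all cubic 3-connected graphs~\cite{Th97} and later for all cubic 2-connected graphs~\cite{Th18}. Less is known when the degrees are only bounded from below. In a 3-connected graph of minimum degree at least 4, \emph{some} longest cycle has a chord~\cite{Th18}. Harvey~\cite{Ha17} showed that, in a graph on $n$ vertices, a minimum degree of order $\sqrt n$ forces a chord in \emph{every} longest cycle, and conjectured that minimum degree 3 suffices for 2-connected graphs. To our knowledge, no constant lower bound on the minimum degree, or even on the connectivity, was known to suffice. Our main result provides such a bound.

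Zhan~\cite{Zh24} proposed a stronger conjecture: for $k\ge 2$, every longest path between two given vertices of a $k$-connected graph has at least $k-1$ internal vertices all of whose neighbours lie on the path. The case $k=2$ implies the conjectures of Thomassen and Harvey, and Li and Liu~\cite{LL} proved it for cubic graphs. We show that it fails for graphs of maximum degree 4.

Both problems are related to the existence of a second Hamiltonian cycle. The proof in~\cite{Th97} combines Thomason's parity argument~\cite{Th78} with an independent dominating set obtained from the theorem of Fleischner and Stiebitz~\cite{FS92}. Probabilistic arguments give such sets in regular graphs of large degree~\cite{Th98} and in graphs of logarithmic minimum degree~\cite{BJ98}. In the opposite direction, Thomassen and Zamfirescu~\cite{TZ21} constructed infinitely many 4-regular 4-connected Hamiltonian graphs with a bounded number of Hamiltonian cycles. Their idea is to meet a degree condition with edges that no competing cycle can use, and they achieve this by joining two copies of a modified Petersen graph.

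Similarly, in Section~2, two copies of the Petersen graph allow us to give every vertex of a cycle an outside neighbour without creating a longer cycle. In Section~3 we add edges to a cycle to meet the hypothesis of a parity theorem of Cameron and Thomassen~\cite{CT20}. There we select the edges so that none of the cycles being counted can use them while having the same length as the given cycle. The second cycle provided by parity must then be longer.

\section{2-connected graphs with a chordless longest cycle}

We begin with graphs which are uniquely Hamiltonian in a strong sense. The cubic graph $K$ below, and the replacement of its vertices by larger graphs, are adapted from the constructions of uniquely Hamiltonian graphs in~\cite{ES80,Fl14,BD24}.

\bigskip

\noindent\textbf{Theorem 1.} \emph{There are infinitely many $3$-connected graphs of maximum degree $4$ having a Hamiltonian cycle $C$ such that, for every $k$, each cycle containing $k$ chords of $C$ misses at least $k$ vertices.}

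\bigskip

\noindent\emph{Proof.} In a graph with a distinguished path or cycle, the \emph{weight} of a subgraph is the number of its vertices plus the number of its edges outside the distinguished path or cycle. Suppose that $H$ is a graph on $w$ vertices with a distinguished Hamiltonian path from $s$ to $t$, that $p$ is a vertex of $H$, and that $b\ge 0$ is a number such that\\[1mm]
(i) every $st$-path has weight at most $w$;\\
(ii) every $sp$-path has weight at most $w+2b$, and every $tp$-path has weight at most $w+b$; and\\
(iii) $w\ge 30b+11$.

\smallskip

Write the Petersen graph as a cycle $v_0v_1\ldots v_8v_0$ with chords $v_1v_5$, $v_4v_8$, $v_7v_2$ and a vertex $z$ adjacent to $v_0,v_3,v_6$. Take a second copy with primed vertices, delete $v_1$ and $v_1'$, and add the edges $v_0v_2'$, $v_0'v_2$, $v_5v_5'$. The resulting cubic graph $K$ contains the 16-cycle
$$C_0=v_2v_3\ldots v_8v_0v_2'v_3'\ldots v_8'v_0'v_2 .$$

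No other cycle of $K$ contains $V(C_0)$. Indeed, a cycle containing $V(C_0)$ uses two of the three new edges, and so yields a cycle through $v_0,\ldots,v_8$ in each Petersen graph. This cycle avoids $z$, as the Petersen graph is non-Hamiltonian. Hence it consists of the paths $v_8v_0v_1$, $v_2v_3v_4$, $v_5v_6v_7$ and a perfect matching of the 6-cycle $v_1v_2v_7v_8v_4v_5v_1$. Since it contains $v_0v_1$ in both copies, the two new edges used are $v_0v_2'$ and $v_0'v_2$. So it also contains $v_1v_2$ in both copies, and this determines the matchings.

Replace each vertex of $C_0$ by a copy of $H$, attaching its two edges of $C_0$ at $s$ and $t$ and its third edge at $p$. Call the new graph $G^*$, and distinguish the cycle $C$ of length $16w$ formed by the edges of $C_0$ and the sixteen Hamiltonian paths.

Every cycle of $G^*$ has weight at most $16w$. A cycle inside a copy of $H$ has weight at most $2w$. Any other cycle meets each copy in a path or not at all, since only three edges leave the copy, and so it corresponds to a cycle of $K$. If that cycle is $C_0$, we apply (i). Otherwise some copy is missed. The five chords of $C_0$ and the passages through $z,z'$ contribute at most 11, so the weight is at most $15(w+2b)+11\le 16w$ by (ii) and (iii).

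Obtain $G$ from $G^*$ by contracting the edges which correspond to $zv_0$ and $z'v_0'$. Then $C$ is a Hamiltonian cycle of $G$, and every cycle of $G$ comes from a cycle of $G^*$ of at least the same weight. A cycle with $k$ chords which misses $m$ vertices has weight $16w-m+k$. Thus $m\ge k$.

We next construct $H$. Let $H_0$ be a single vertex $s=t=p$, with $w=1$ and $b=0$. To form $H_{j+1}$, take three copies $A,B,M$ of $H_j$ and a new vertex $h$. Join them into a Hamiltonian path by the edges $t_As_B$, $t_Bt_M$, $s_Mh$, add the edges $p_Ah$ and $p_Bh$, and put $s=s_A$, $t=h$, $p=p_M$. A path between two of $s,t,p$ meets each of $A,B,M$ in a path or not at all. If $H_j$ satisfies (i) and (ii), and $w\ge 2b+1$, then the possible routes and upper bounds for their weights are as follows.
$$
\begin{array}{ll|ll|ll}
\multicolumn{2}{c|}{s\mbox{ to }t}&\multicolumn{2}{c|}{s\mbox{ to }p}&\multicolumn{2}{c}{t\mbox{ to }p}\\ \hline
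ABMh & 3w+1    & ABM  & 3w+b    & hM   & w+2b+1\\
ABh  & 2w+2b+2 & ABhM & 3w+4b+2 & hBM  & 2w+2b+2\\
Ah   & w+2b+2  & AhM  & 2w+4b+2 & hABM & 3w+2b+2\\
     &         & AhBM & 3w+4b+3 &      &
\end{array}
$$
So $H_{j+1}$ satisfies (i) and (ii) with the parameters $w'=3w+1$ and $b'=2b+1$, and again $w'\ge 2b'+1$. For $H_j$ we have $w=(3^{j+1}-1)/2$ and $b=2^j-1$, and (iii) holds whenever $j\ge 8$.

With $H=H_j$, all degrees in $G$ are 3 or 4, and it remains to check the connectivity. The Petersen graph minus $z,v_0$ has the spanning cycle $v_1v_2v_3v_4v_8v_7v_6v_5v_1$, so contracting $zv_0$ leaves a 3-connected graph. Joining two 3-connected graphs at cubic vertices, as we did, preserves 3-connectivity. From the resulting graph we reach $G$ by repeatedly replacing a vertex $v$ by $H_1=K_4-sp$, where each of $s,t,p$ receives at least one of the edges at $v$. This too preserves 3-connectivity. Deleting two vertices outside $H_1$ clearly leaves a connected graph. If at least one of the two deleted vertices is in $H_1$, then the part outside $H_1$ stays connected, and every remaining vertex of $H_1$ has a path to it. \hfill $\Box$

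\bigskip

Subdivide each chord of $C$ once. We get a 2-connected graph of maximum degree 4 in which $C$ is a chordless longest cycle and every vertex of $C$ has a neighbour outside $C$. For any edge $xy$ of $C$, the path $C-xy$ is a longest $xy$-path, so Zhan's conjecture is false.

If we replace each chord by many paths of length 2 instead, then $C$ is still a longest cycle and its vertices have arbitrarily large degree. So the degree condition in the next theorem cannot be restricted to the vertices of the cycle.

\section{2-connected graphs of large minimum degree}

We shall use three known results.

\medskip

\noindent (A) (Cameron and Thomassen~\cite{CT20}.) In a graph having a vertex of odd degree, every edge lies in an even number of cycles containing all vertices of odd degree.

\smallskip

\noindent (B) (Fleischner and Stiebitz~\cite{FS92}.) Given pairwise disjoint triples of vertices in a cycle, or in a disjoint union of paths, there is an independent set consisting of one vertex from each triple. This follows from the 3-colourability of graphs which decompose into a Hamiltonian cycle and disjoint triangles covering all vertices: discard the vertices outside the triples and the edges inside them, and complete the rest to a cycle, using auxiliary triples if necessary.

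\smallskip

\noindent (C) (Haxell~\cite{Ha01}.) If the vertices of a graph of maximum degree at most $\Delta$, where $\Delta\ge1$, are partitioned into sets of size at least $2\Delta$, then some independent set meets each of these sets.

\medskip

Let $U$ be a non-empty set of vertices in a graph $H$, and let $T$ be a cycle containing $U$. We call $T$ \emph{rigid} if there is exactly one set $J\subseteq E(H)\setminus E(T)$ which has odd degree at every vertex of $U$ and even degree at every vertex outside $T$. No condition is imposed at the vertices of $V(T)\setminus U$, which we call \emph{free}. If $T$ is rigid, then $H-E(T)$ is a forest with at most one free vertex in each component, for otherwise $J$ could be changed along a cycle or along a path joining two free vertices.

\bigskip

\noindent\textbf{Lemma.} \emph{Every edge $e$ of $H$ lies in an even number of rigid cycles.}

\bigskip

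\noindent\emph{Proof.} Count the pairs $(H',T)$ where $H'$ is a spanning subgraph of $H$ in which all vertices of $U$ have odd degree, and $T$ is a cycle of $H'$ containing $e$ and all vertices of odd degree in $H'$. By (A), their number is even. For a fixed $T$, the possible sets $E(H')\setminus E(T)$ are the sets $J$ above. These are the solutions of a linear system over $\mathbb{F}_2$, so their number is odd precisely when $T$ is rigid. \hfill $\Box$

\bigskip

\noindent\textbf{Theorem 2.} \emph{Every longest cycle in a $2$-connected graph of minimum degree at least $300\,000$ has a chord.}

\bigskip

\noindent\emph{Proof.} Suppose that $C$ is a chordless longest cycle in such a graph $G$. A \emph{piece} is a component of $G-V(C)$. A vertex of $C$ is \emph{attached} to a piece if it has a neighbour in it, and \emph{doubly attached} if it has at least two. The two neighbours of a vertex along $C$ are its \emph{$C$-neighbours}. We shall construct a forest $F$ whose edges join pieces, regarded as single vertices, to vertices attached to them, and then apply the Lemma to $C\cup F$.

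\medskip

\noindent\emph{Bases and hubs.} We choose pieces $Q$, called \emph{bases}, and sets $A(Q)$, one at a time. As long as some piece $Q$ not yet chosen has at least 216 attached vertices each lying in fewer than 12 of the sets defined so far, we choose $Q$ and let $A(Q)$ consist of all such vertices. At the end, a vertex lying in 12 of the sets $A(Q)$ is a \emph{hub}, and the corresponding pieces are \emph{its bases}. Every other vertex of $C$ is attached to fewer than 12 bases. Every piece which is not a base has fewer than 216 attached vertices which are not hubs.

As $216=12\cdot 18$, Hall's theorem gives pairwise disjoint 18-element subsets of the sets $A(Q)$. Split them into triples and apply (B). We obtain pairwise disjoint 6-element sets $P(Q)\subseteq A(Q)$ whose union is independent in $C$. We call them the \emph{large pools}.

\medskip

\noindent\emph{The remaining vertices.} To each vertex $v$ of $C$ which is neither a hub nor in a large pool we assign a piece $\pi(v)$ to which it is attached. If $v$ is doubly attached to some piece, we let $\pi(v)$ be such a piece. Each of the other vertices is attached to more than 216 pieces which are not bases, because $C$ is chordless. By Hall's theorem we can assign to these vertices distinct pieces which are not bases.

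Call $v$ \emph{light} if $\pi(v)$ has only one vertex, and \emph{inert} otherwise. If $v$ is light, then $\pi(v)$ is not a base and is assigned to no other vertex. The hubs attached to $\pi(v)$ are then the \emph{options} of $v$. By the degree condition at $\pi(v)$, there are more than $270\,000$ of them.

A piece is \emph{long} if it is assigned to an inert vertex and is not a base. For each long piece $Q$ there is a set $W(Q)\supseteq\pi^{-1}(Q)$ of at least two attached vertices, any two of which are joined to $Q$ by two disjoint edges. Indeed, if $|\pi^{-1}(Q)|\ge2$, we take $W(Q)=\pi^{-1}(Q)$, in which all vertices but at most one are doubly attached to $Q$. Suppose $\pi^{-1}(Q)=\{v\}$. As $G$ is 2-connected, there are two disjoint edges between $Q$ and $C$. One of them is disjoint from some edge joining $v$ to $Q$, and we let $W(Q)$ consist of $v$ and the end of that edge on $C$.

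Let $L$ be the bipartite graph joining each long piece $Q$ to $W(Q)$, and let $Z$ be the set of vertices to which a long piece is assigned. A component of $L$ whose vertices on $C$ all belong to $Z$ is an \emph{island}. It is \emph{odd} or \emph{even} according to the number of these vertices. Fix a spanning forest $F_0$ of $L$ each of whose components either spans an island or contains exactly one vertex of $V(C)\setminus Z$. Every odd island has at least three vertices on $C$. We choose three of them and call this set a \emph{small pool}. All pools, large and small, are pairwise disjoint.

\medskip

\noindent\emph{Ordering the pools.} For a vertex $v$ of $C$, let $\mathcal N(v)$ be the set of pools containing a $C$-neighbour of $v$. For a hub $h$, let $\mathcal D(h)$ consist of the pools in $\mathcal N(h)$ and the pools of the 12 bases of $h$. Given a linear order of the pools, call a non-inert vertex $v$ of $C$ \emph{good} if\\[1mm]
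(i) $v$ is in a large pool which lies above all pools in $\mathcal N(v)$; or\\
(ii) $v$ is a hub in no pool, and the pool of one of its bases lies above all pools in $\mathcal N(v)$; or\\
(iii) $v$ is light and has an option $h$ such that all pools in $\mathcal D(h)$ lie above all pools in $\mathcal N(v)$.\\[1mm]
Here ``above'' means strictly above. The other non-inert vertices are \emph{bad}. Give cost 13 to the vertices of large pools and cost 1 to the others, and fix an order minimizing the total cost of the bad vertices. We claim that\\[1mm]
(1) all vertices of large pools are good, and each $A(Q)$ contains at most 12 bad hubs;\\
(2) each hub is an option of at most 300 bad light vertices.

\smallskip

If some pools are moved to the top of the order, then a good vertex stays good unless it has a $C$-neighbour in a moved pool. The vertices with a $C$-neighbour in a given large pool have total cost at most 12, since the union of the large pools is independent. For a small pool the corresponding bound is $6\cdot13=78$.

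After moving $P(Q)$ to the top, all vertices of $P(Q)$ and all hubs in $A(Q)$ are good, except possibly those with a $C$-neighbour in $P(Q)$ and those lying in another large pool. By minimality, the bad vertices of $P(Q)$ and the bad hubs in $A(Q)$ outside the pools have total cost at most 12. As this holds for every $Q$, we get (1). After moving $\mathcal D(h)$ to the top, every light vertex with option $h$ is good unless it has a $C$-neighbour in a moved pool. So at most $12\cdot12+2\cdot78=300$ of these vertices are bad, which is (2).

\medskip

\noindent\emph{The roots.} We shall choose a set $S$ of \emph{roots}, independent in $C$ and consisting of one vertex from each pool, such that\\[1mm]
(3) every bad light vertex has an option $h$ such that each root which is a $C$-neighbour of $h$ has an inert $C$-neighbour.

\smallskip

The \emph{window} of a hub is the set of five vertices at distance at most 2 from it along $C$. Consider the pairs $(v,h)$ where $v$ is a bad light vertex and $h$ is an option of $v$. Join two distinct pairs if the windows of their hubs meet a common pool. A window meets at most 5 pools and a pool meets at most 30 windows, so by (2) all degrees are at most $5\cdot30\cdot300=45\,000$. Split the pairs of each $v$ into three sets of size at least $90\,000$ and apply (C). This selects three options for each bad light vertex so that every pool meets the window of at most one selected pair.

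A large pool is independent, so at least three of its six vertices lie in no selected window. Take three such vertices from each large pool. Together with the small pools, these form a family of disjoint triples. Let $\Gamma$ be the subgraph of $C$ induced by their union.

For a selected option $h$, let $X(h)$ be the set of those $C$-neighbours of $h$ which lie in a small pool and have no inert $C$-neighbour. The sets $X(h)$ of distinct selected pairs are disjoint. Their vertices are isolated in $\Gamma$, because their $C$-neighbours are not inert and lie in a selected window.

For each bad light vertex, with selected options $h_1,h_2,h_3$, add edges to $\Gamma$ as follows. Join the first vertex of $X(h_1)$, if there is one, to all of $X(h_2)$, and join the second, if there is one, to all of $X(h_3)$. Every independent set now misses one of these three sets. The new graph is still a disjoint union of paths, or is $C$ itself. Thus (B) gives an independent set $S$ meeting each triple once. A root in a selected window lies in a small pool, and so (3) holds.

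\medskip

\noindent\emph{The forest.} Let $F$ consist of $F_0$ and the following edges.
\begin{itemize}
\item Each vertex of a large pool $P(Q)$ is joined to $Q$.
\item Each good hub in no pool is joined to a base as in (ii). Each bad hub is joined to one of its bases, and distinct bad hubs are joined to distinct bases. This is possible by (1) and Hall's theorem.
\item For each light vertex $v$, the piece $\pi(v)$ is joined to $v$ and to one option $h(v)$, chosen as in (iii) if $v$ is good and as in (3) if $v$ is bad.
\item Each inert vertex $v$ such that $\pi(v)$ is a base is joined to $\pi(v)$.
\end{itemize}
Then $F$ is a forest containing $V(C)$, and each of its components either spans an island or contains exactly one base. The even islands contain no root, and every other component contains exactly one.

Put $H=C\cup F$ and $U=V(C)\setminus S$. In a tree, prescribed degree parities at all vertices but one are realized by exactly one edge set. The same holds when parities with even sum are prescribed at all vertices. Hence $C$ is rigid. By the Lemma, $H$ has a rigid cycle $T\ne C$.

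\medskip

\noindent\emph{The second cycle.} Let $Y\neq\emptyset$ be the set of pieces on $T$, and let $M=S\setminus V(T)$. Then $T-Y$ consists of $|Y|$ disjoint subpaths of $C$, possibly trivial. They leave $|Y|$ gaps on $C$, each with at most one interior vertex, since $S$ is independent. So $T$ has length $|V(C)|-|M|+|Y|\ge |V(C)|$.

Replacing each piece on $T$ by a path through it gives a cycle of $G$, which cannot be longer than $C$. This has two consequences. First, $|M|=|Y|$, and every gap has exactly one interior vertex. So the edges of $C$ outside $T$ are those incident with $M$, and the vertices of $C$ incident with an edge of $T\cap F$ are exactly the $C$-neighbours of vertices of $M$. We call these vertices \emph{sides}. Second, no piece on $T$ can be replaced by a path with two or more vertices. Hence\\[1mm]
(4) $T$ contains no long piece, and no side is inert.\\[1mm]
For the last assertion, note that $F$ joins an inert vertex only to long pieces or to a base to which it is doubly attached.

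\smallskip

The forest $F'=H-E(T)$ arises from $F$ by deleting $2|Y|$ edges and adding the $2|M|$ edges of $C$ incident with $M$. So $F'$ has as many components as $F$. It also has exactly $|S|$ free vertices, namely those in $(S\setminus M)\cup Y$, and no two of them are in the same component. By (4), the trees spanning the even islands are components of $F'$, and they contain no free vertex. It follows that\\[1mm]
(5) every other component of $F'$ contains a free vertex.

\smallskip

Let $x$ be the vertex of $M$ whose pool $P$ is lowest. For every side $v$, the set $\mathcal N(v)$ contains $P$ or a pool above $P$. We deduce that\\[1mm]
(6) if $v$ is light and $\pi(v)\in Y$, then $P\notin\mathcal D(h(v))$;\\
(7) if $P=P(Q)$ is a large pool, then $Q\notin Y$.

\smallskip

In (6), both $v$ and $h(v)$ are sides. By (4), no vertex of $M$ has an inert $C$-neighbour, so $h(v)$ cannot be as in (3). Thus $v$ is good, and (iii) shows that all pools in $\mathcal D(h(v))$ lie above $P$. To see (7), suppose $Q\in Y$. Its two neighbours on $T$ are sides, so they are not inert, and by (i) and (ii) they are not good. By (1), both are bad hubs. But $F$ joins at most one bad hub to $Q$.

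Let $F_x$ be the component of $F$ containing $x$. Each piece in $F_x$ is long, or is the base with pool $P$, or equals $\pi(v)$ for a light vertex $v$ with $P\in\mathcal D(h(v))$. By (4), (6) and (7), no edge of $F_x$ lies in $T$. Hence $F_x$ contains no side and no free vertex, and its only vertex in $M$ is $x$.

Now let $p$ be either $C$-neighbour of $x$. It is neither inert nor a root, so its component of $F$ has a root different from $p$. Let $F_p$ be the subtree formed by the vertices whose path in $F$ to this root contains $p$. Each piece in $F_p$ is long, or equals $\pi(v)$ for a light vertex $v$ with $h(v)=p$, in which case $P\in\mathcal D(h(v))$. By (4) and (6), no edge of $F_p$ lies in $T$. Thus $F_p$ contains no root, no free vertex, and no side other than $p$.

As $p$ is a side, $T$ contains the edge of $F$ leading from $p$ towards the root. It contains no other edge of $F$ at $p$, so it also contains the edge of $C$ at $p$ other than $px$. Therefore $px$ is the only edge of $F'$ leaving $F_p$.

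Consequently $F_x$, the two trees $F_p$, and the two edges of $C$ at $x$ form a component of $F'$ with no free vertex. This component contains the root $x$, so it does not span an even island. This contradicts (5). \hfill $\Box$

\end{document}
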